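\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newcommand\HH{\mathbb{H}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\VV{\mathcal{V}}
\newcommand\eps{\varepsilon}
\newcommand\vol{\mathrm{vol}(\Gamma\backslash\HH)}
\newcommand\PSL{\mathrm{PSL}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Variance and distribution in hyperbolic counting]{Variance and Limiting Distribution in\\ Hyperbolic Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give the sharp form of Cherubini's theorems on moments and tails of almost periodic functions, and then study the normalized remainder $e(s,z,w)$ in the hyperbolic circle problem, which falls just outside their range. For every cofinite group and all $z,w$, its mean square over $[0,T]$ is $O(\log T)$; the previous bound was $O(T)$. For every $z$, and all $w$ outside a set of Hausdorff dimension zero, it has a limiting distribution and finite variance, given by the series predicted by Cherubini and Risager. The same holds at Heegner points of different squarefree discriminants. For almost every $w$ all moments of order less than six exist. For cocompact groups we reduce the boundedness of the mean square at almost every diagonal point to an equivalent condition on the eigenvalues.
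\end{abstract}

\maketitle

\section{Introduction}

Normalized error terms in number theory can often be expanded in trigonometric series, and one would like to deduce that they have asymptotic moments and a limiting distribution. Wintner \cite{Wi} did this for the prime number theorem, under the Riemann hypothesis, and Heath-Brown \cite{HB} for the Gauss circle problem. General criteria are due to Akbary, Ng and Shahabi \cite{ANS} and to Cherubini \cite{Che}. The remainder in the hyperbolic circle problem narrowly escapes these criteria. Our main results concern that remainder, and are stated in \S\ref{sub:intro}. We first determine how far the general criterion of \cite{Che} reaches.

For $p\geq1$ write
\[
\|f\|_{p,T}=\Big(\frac1T\int_0^T|f(y)|^p\,dy\Big)^{1/p},\qquad \|f\|_{B^p}=\limsup_{T\to\infty}\|f\|_{p,T}.
\]
A real function $f$ is \emph{$B^p$-almost periodic} if it is a limit of trigonometric polynomials in this seminorm. It then has a limiting distribution $\mu$, and
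\begin{equation}\label{eq:dist}
\lim_{T\to\infty}\frac1T\int_0^T g(f(y))\,dy=\int_\RR g\,d\mu
\end{equation}
for every continuous $g(x)\ll1+|x|^p$ (Lemma \ref{lem:Bp}). In particular, the moments of $f$ of order at most $p$ exist and equal those of $\mu$.

\begin{definition}[{\cite[Def.~1.1]{Che}}]
A real function $\phi\in L^p_{\rm loc}([0,\infty))$ is a \emph{$(p,\beta)$-function} if there are positive numbers $\lambda_n$ increasing to infinity, complex numbers $r_n$, and a non-decreasing function $X(Y)\to\infty$ such that the sums $S_U(y)=2\Re\sum_{\lambda_n\leq U}r_ne^{i\lambda_ny}$ satisfy, for some $y_0>0$,
\[
\lim_{Y\to\infty}\frac1Y\int_{y_0}^Y|\phi-S_{X(Y)}|^p\,dy=0,
\qquad\text{and}\qquad
\sum_{T\leq\lambda_n\leq T+1}|r_n|\ll T^{-\beta}.
\]
\end{definition}

\begin{theorem}\label{thm:general}
Let $\phi$ be a $(p,\beta)$-function, where $p\geq2$ is real.
\begin{enumerate}
\item[(i)] If $\beta>1-1/p$, then $\phi$ is $B^p$-almost periodic.
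\item[(ii)] If $1/2<\beta<1$, its limiting distribution satisfies $\mu(\{|x|>S\})\ll S^{-1/(1-\beta)}$.
\end{enumerate}
For $\beta=1-1/p$ it can happen that $\|\phi\|_{p,T}\to\infty$, and the exponent in {\rm(ii)} is attained.
\end{theorem}

\begin{remark}
In \cite[Th.~1.3]{Che}, $p$ is an integer, and an additional uniform bound on $\phi-S_{X(Y)}$ is assumed when $p$ is odd. The moments are identified with those of $\mu$ for $\beta>1-1/(2p+4)$ in \cite[Cor.~1.14]{Che}, and the tail exponent in \cite[Th.~1.10]{Che} is $(2\beta-1)/(2-2\beta)$. Theorem \ref{thm:general} is a short application of the Hausdorff--Young inequality. The hyperbolic remainder corresponds to the excluded endpoint $p=2$, $\beta=1/2$, and needs other ideas.
\end{remark}

\subsection{Applications to the hyperbolic circle problem}\label{sub:intro}

Let $\Gamma\leq\PSL(2,\RR)$ be cofinite. Let $\phi_j$ be real orthonormal eigenfunctions spanning the discrete spectrum, with eigenvalues $1/4+t_j^2$, and let $E_{\mathfrak a}$ be the Eisenstein series. The counting function $N(s,z,w)=\#\{\gamma\in\Gamma:d(z,\gamma w)\leq s\}$ has the main term
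\begin{align*}
M(s,z,w)={}&\frac{\pi e^s}{\vol}+\sqrt\pi\sum_{t_j\in(0,i/2)}\frac{\Gamma(|t_j|)}{\Gamma(3/2+|t_j|)}e^{s(1/2+|t_j|)}\phi_j(z)\phi_j(w)\\
&+4(s+2\log2-2)e^{s/2}\sum_{t_j=0}\phi_j(z)\phi_j(w)+e^{s/2}\sum_{\mathfrak a}E_{\mathfrak a}(z,\tfrac12)\overline{E_{\mathfrak a}(w,\tfrac12)}.
\end{align*}
The normalized remainder is $e(s,z,w)=e^{-s/2}(N(s,z,w)-M(s,z,w))$.

Phillips and Rudnick \cite[\S3.8]{PR} raised, for $z=w$, the question whether $T^{-1}\int_0^T|e(s,z,w)|^2ds$ has a finite limit. Cherubini and Risager \cite{CR} proved the analogous statement for fractional integrals of $e$, for cocompact and congruence groups. They proposed as the value of the limit
\begin{equation}\label{eq:V}
V(z,w)=2\pi\sum_{t>0}\frac{|\Gamma(it)|^2}{|\Gamma(3/2+it)|^2}\Big|\sum_{t_j=t}\phi_j(z)\phi_j(w)\Big|^2.
\end{equation}
For $e$ itself, Cherubini \cite[Th.~1.15]{Che}, improving on Chamizo \cite{Cha2}, showed that
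\begin{equation}\label{eq:old}
\int_T^{T+1}|e(s,z,w)|^2ds\ll T.
\end{equation}
Chatzakos, Cherubini, Lester and Risager \cite{CCLR} replaced $T$ by $T^{3/4}$ for Heegner points of different squarefree discriminants. For cocompact groups, Chatzakos and Dimakis \cite[Th.~1.6, 1.7]{CD} replaced it by $\log T$ for every $z$ and almost every $w$, and showed that the left side of \eqref{eq:old} is unbounded when $z=w$. This last fact does not decide whether the mean over $[0,T]$ is bounded. Their maximal estimates have been applied to other counting problems by Voskou \cite{Vo}.

Our first result holds at all points. It extends \eqref{eq:old} to intervals of length $T/\log T$.

\begin{theorem}\label{thm:all}
Let $\Gamma$ be cofinite and $z,w\in\HH$. For $T\geq3$ and $1\leq H\leq T$,
\[
\int_T^{T+H}|e(s,z,w)|^2ds\ll T+H\log T.
\]
In particular, $T^{-1}\int_0^T|e(s,z,w)|^2ds\ll\log T$.
\end{theorem}

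Outside a very thin set of $w$ we answer the question of the variance completely.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be cofinite and $z\in\HH$.
\begin{enumerate}
\item[(i)] There is a Borel set $\mathcal N_z\subset\HH$, of Hausdorff measure zero for the gauge $(\log\log(1/r))^{-\kappa}$ for every $\kappa>1$, with the following property. For $w\notin\mathcal N_z$ the function $e(\cdot,z,w)$ is $B^2$-almost periodic, so it has a limiting distribution, and
\[
\lim_{T\to\infty}\frac1T\int_0^T|e(s,z,w)|^2ds=V(z,w)<\infty.
\]
\item[(ii)] If $\Gamma=\PSL(2,\ZZ)$ and $z,w$ are Heegner points of different squarefree discriminants, then $w\notin\mathcal N_z$.
\item[(iii)] For all $w$ outside a set of Hausdorff dimension zero, and $T\geq3$,
\[
\int_T^{T+1}|e(s,z,w)|^2ds\ll_{z,w}\log T.
\]
\end{enumerate}
\end{theorem}

In particular $\mathcal N_z$ has Hausdorff dimension zero. To our knowledge, neither finite variance nor a limiting distribution was previously known for any $\Gamma,z,w$. If we discard a null set, we obtain higher moments too.

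\begin{theorem}\label{thm:moments}
Let $\Gamma$ be cofinite and $z\in\HH$. For almost every $w$, the function $e(\cdot,z,w)$ is $B^p$-almost periodic for every $p<6$. In particular, its first five moments exist and equal those of its limiting distribution.
\end{theorem}

We do not prove that $\mathcal N_z$ is empty, nor that $z\notin\mathcal N_z$. The last theorem identifies what is missing on the diagonal. We write $dz$ for hyperbolic area and, for $\Gamma$ cocompact, put
\[
\bar e(s)=\frac1{\vol}\int_{\Gamma\backslash\HH}e(s,z,z)\,dz,\qquad
\mathcal P(T)=\sum_{\substack{0<t_j,t_l\leq e^T\\|t_j-t_l|\leq1/T}}(t_jt_l)^{-3/2}.
\]

\begin{theorem}\label{thm:diag}
Let $\Gamma$ be cocompact. For almost every $z$, the function $e(\cdot,z,z)-\bar e$ is $B^2$-almost periodic. As $T\to\infty$, the mean $T^{-1}\int_0^T|e(s,z,z)|^2ds$ is bounded for almost every $z$ if $\mathcal P(T)$ is bounded, and unbounded for almost every $z$ otherwise.
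\end{theorem}

\begin{remark}
If $\mathcal P$ is bounded, then $\sum_{t>0}\#\{j:t_j=t\}^2\,t^{-3}<\infty$. B\'erard's bound \cite{Be} of $O(t/\log t)$ for the multiplicities just fails to give this. A version of Theorem \ref{thm:main}(i) without exceptions would therefore carry information on multiplicities that goes beyond B\'erard's bound.
\end{remark}

\begin{remark}
Theorem \ref{thm:all} comes from combining B\'erard's bound with Gallagher's lemma \cite{Ga}. For the other results we control all $T$ at once by the square variation of the spectral function. We estimate it by a form of the variational Rademacher--Menshov inequality of Lewko and Lewko \cite{LL} in which the loss does not depend on the number of eigenvalues. The almost orthogonality in $w$ is of the kind found in Chamizo's large sieve \cite{Cha1}. Theorem \ref{thm:main}(iii) refines \cite[Th.~1.6]{CD}, and its proof is likewise of Borel--Cantelli type.
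\end{remark}

\section{Asymptotic moments and limiting distribution}

In this section we prove Theorem \ref{thm:general}. We start with two standard lemmas.

\begin{lemma}\label{lem:Bp}
If $f$ is $B^p$-almost periodic, there is a probability measure $\mu$ such that \eqref{eq:dist} holds for every continuous $g(x)\ll1+|x|^p$.
\end{lemma}

\begin{proof}
The probability measures with finite $p$-th moment are complete for the Wasserstein distance $W_p$, and convergence in $W_p$ is equivalent to convergence of the integrals of all such $g$ \cite[Th.~6.9, 6.18]{Vi}. Let $\mu_T(f)$ be the distribution of $f$ on $[0,T]$. If $P$ is a real trigonometric polynomial, then $\mu_T(P)$ converges, since $P$ is bounded and each power of $P$ has a mean value. As $W_p(\mu_T(f),\mu_T(P))\leq\|f-P\|_{p,T}$, the family $\mu_T(f)$ is Cauchy as $T\to\infty$.
\end{proof}

For a finite complex measure $\sigma$ on $\RR$ write $\hat\sigma(s)=\int e^{its}d\sigma(t)$. The case $p=2$ of the next lemma is Gallagher's.

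\begin{lemma}\label{lem:HY}
For $p\geq2$, $1/p+1/p'=1$ and $H>0$,
\[
\Big(\frac1H\int_{-H}^H|\hat\sigma(s)|^pds\Big)^{1/p}\ll\Big(H\int_\RR|\sigma([x,x+1/H))|^{p'}dx\Big)^{1/p'}.
\]
\end{lemma}

\begin{proof}
The Fourier transform of $x\mapsto\sigma([x,x+1/H))$ has modulus $|\hat\sigma(s)|\,|2\sin(s/2H)/s|$, which is $\gg|\hat\sigma(s)|/H$ for $|s|\leq H$. Apply the Hausdorff--Young inequality.
\end{proof}

Applying this to $e^{iyt}\sigma$ with $p=2$ we get, uniformly in $y$,
\begin{equation}\label{eq:pairs}
\frac1H\int_{y-H}^{y+H}|\hat\sigma(s)|^2ds\ll(|\sigma|\times|\sigma|)\{(t,t'):|t-t'|\leq1/H\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\beta>1-1/p$. By Lemma \ref{lem:HY} with $H=1$, the $L^p$ norm of $S_X-S_U$ on any unit interval is $\ll(\sum_{n\geq U-1}n^{-\beta p'})^{1/p'}$, uniformly in $X\geq U\geq2$. Hence
\[
\|\phi-S_U\|_{B^p}\ll U^{1-1/p-\beta},
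\]
which proves (i). In (ii) we have $|S_U|\leq CU^{1-\beta}$, and we choose $U$ with $CU^{1-\beta}=S/2$. Since $\phi$ is a $(2,\beta)$-function, Chebyshev's inequality gives
\[
\mu(\{|x|>S\})\leq4S^{-2}\|\phi-S_U\|_{B^2}^2\ll U^{-1}\ll S^{-1/(1-\beta)}.
\]

For the examples let $P_N(y)=\sum_{n\leq N}n^{-\beta}\cos ny$. For $0<\beta<1$ we have $P_\infty(y)\sim c_\beta|y|^{\beta-1}$ as $y\to0$, with $c_\beta>0$ \cite[Ch.~V, \S2]{Zy}. So for $\beta>1/2$ the $(2,\beta)$-function $P_\infty$ attains the exponent in (ii).

Now let $\beta=1-1/p$, $X(y)=\lfloor\log\log(y+16)\rfloor$ and $\phi(y)=P_{X(y)}(y)$. Since $X(Y)-X(y)\leq1$ for $\sqrt Y\leq y\leq Y$, we have $\|\phi-P_{X(Y)}\|_{p,Y}\to0$. Thus $\phi$ is a $(p,\beta)$-function. By Fatou's lemma $\int_0^{2\pi}|P_N|^p\to\infty$, and so $\|\phi\|_{p,Y}\to\infty$.
\end{proof}

\section{Square variation}

The square variation of a finite complex measure $\sigma$ on $\RR$ is
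\[
\|\sigma\|_\VV=\sup_{x_0<\dots<x_n}\Big(\sum_{i=1}^n|\sigma([x_{i-1},x_i))|^2\Big)^{1/2}.
\]
Rational $x_i$ suffice, so no problems of measurability arise below. The square variation is at most $|\sigma|(\RR)$, and it does not increase when $\sigma$ is restricted to an interval $[x,x')$.

\begin{lemma}\label{lem:gal}
For every $H>0$ we have $H^{-1}\int_{-H}^H|\hat\sigma|^2\ll\|\sigma\|_\VV^2$. If $\sigma$ is carried by disjoint intervals $J=[x,x')$ of length at least $c/H$, then also
\[
\frac1H\int_{-H}^H|\hat\sigma|^2\ll_c\sum_J\|\sigma|_J\|_\VV^2.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:HY} the left side is $\ll\int_0^1\sum_{j\in\ZZ}|\sigma([\frac{j+\theta}H,\frac{j+1+\theta}H))|^2d\theta$. Each interval in this sum meets $O_c(1)$ of the $J$.
\end{proof}

\begin{lemma}\label{lem:RM}
Let $\Omega$ be a $\sigma$-finite measure space, $t:\Omega\to\RR$ measurable and $v\in L^2(\Omega)$. Let $u_w\in L^2(\Omega)$ depend measurably on a point $w$ of a probability space with measure $\nu$. Suppose that, for some $A>0$ and $0<\eps\leq1$,
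\[
\|u_w\|^2\leq A,\qquad\int|\langle f,u_w\rangle|^2d\nu(w)\leq\eps A\|f\|^2\quad\text{for all }f\in L^2(\Omega).
\]
Then the measures $\sigma_w(I)=\langle\mathbf 1_{t\in I}\,v,u_w\rangle$ satisfy
\[
\int\|\sigma_w\|_\VV^2\,d\nu(w)\ll A\|v\|^2\,\eps\log^2(2/\eps).
\]
\end{lemma}

\begin{proof}
We may take $A=\|v\|=1$. Let $\lambda$ be the law of $t$ under the probability density $|v|^2$. On $\Omega\times[0,1]$ put
\[
\theta(\omega,y)=\lambda((-\infty,t(\omega)))+y\,\lambda(\{t(\omega)\}),
\]
and regard $v,u_w$ as independent of $y$. Both hypotheses persist. Under $|v|^2$ the function $\theta$ is uniform on $[0,1]$, and $\{t<x\}=\{\theta<\lambda((-\infty,x))\}$ up to a null set. Replacing $t$ by $\theta$ therefore does not decrease $\|\sigma_w\|_\VV$. So we may assume that $\lambda$ is Lebesgue measure on $[0,1)$.

Let $N=\lceil\log_2(1/\eps)\rceil$. Every interval $I\subset[0,1)$ is a disjoint union of at most two dyadic intervals of each length $2^{-j}$, $0\leq j\leq N$, and of a set $I^*$ of measure at most $2\eps$. By Cauchy--Schwarz, $|\sigma_w(I^*)|^2\leq2\eps\|\mathbf 1_{t\in I}u_w\|^2$. Summing over disjoint intervals $I$ gives
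\[
\|\sigma_w\|_\VV\leq\sqrt2\sum_{j=0}^N\Big(\sum_{D\text{ dyadic},\ |D|=2^{-j}}|\sigma_w(D)|^2\Big)^{1/2}+\sqrt{2\eps}.
\]
For each $j$ the inner sum has $\nu$-integral at most $\eps\sum_D|D|=\eps$. The lemma follows from Minkowski's inequality.
\end{proof}

\section{Applications to hyperbolic counting}

In this section we prove Theorems \ref{thm:all} and \ref{thm:main}. All points lie in a fixed compact subset of $\HH$, on which the implied constants may depend.

We treat the discrete and continuous spectrum together. Let $\Omega$ be the disjoint union of $\{j:t_j>0\}$, with counting measure, and one copy of $\RR$ for each cusp, with measure $dr/4\pi$. Put
\[
t(j)=t_j,\quad t(\mathfrak a,r)=|r|,\qquad v_z(j)=\phi_j(z),\quad v_z(\mathfrak a,r)=E_{\mathfrak a}(z,\tfrac12+ir).
\]
For bounded $I\subset[0,\infty)$ let $m_{z,w}(I)=\int_{t\in I}v_z\overline{v_w}$. This measure is real, because conjugation acts on the Eisenstein series by $r\mapsto-r$.

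The spherical function is
\begin{equation}\label{eq:sph}
\Phi_t(r)=\frac1\pi\int_0^\pi(\cosh r+\sinh r\cos\theta)^{-1/2+it}d\theta.
\end{equation}
A smooth compactly supported radial kernel $k$ and its Selberg--Harish-Chandra transform $h$ are related by
\[
h(t)=2\pi\int_0^\infty k(r)\Phi_t(r)\sinh r\,dr,\qquad k(r)=\frac1{2\pi}\int_0^\infty h(t)\Phi_t(r)\,t\tanh(\pi t)\,dt.
\]
The pretrace formula \cite[Th.~7.4]{Iw} reads
\begin{equation}\label{eq:pretrace}
\sum_{\gamma\in\Gamma}k(d(z,\gamma w))=\sum_{t_j\in[0,i/2]}h(t_j)\phi_j(z)\phi_j(w)+\int h\,dm_{z,w}.
\end{equation}

\subsection{Short spectral windows}

Fix $0<c_0\leq1$ and an even function $\chi\geq0$ with $\chi\geq1$ on $[-1,1]$, whose Fourier transform is smooth and supported in $[-c_0,c_0]$. For $\tau\geq100$ and $1\leq L\leq\frac14\log\tau$ put
\[
h(t)=\chi(L(t-\tau))+\chi(L(t+\tau)),\qquad u_w=h(t)^{1/2}v_w,\qquad G(w,w')=\langle u_w,u_{w'}\rangle.
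\]
The corresponding kernel $k$ is supported in $r\leq c_0L$.

\begin{lemma}\label{lem:kernel}
We have $\Phi_t(r)\ll(1+t\sinh r)^{-1/2}$ for $t\geq1$, and
\begin{equation}\label{eq:k}
k(r)\ll\frac\tau L(1+\tau\sinh r)^{-1/2}.
\end{equation}
For $r\geq2/\tau$,
\begin{equation}\label{eq:osc}
k(r)=\sum_\pm e^{\pm i\tau r}A_\pm(r)+O(\tau^{-9}),\qquad |A_\pm(r)|+r|A_\pm'(r)|\ll(\tau/r)^{1/2}.
\end{equation}
Moreover,
\begin{equation}\label{eq:G}
\begin{split}
G(w,w')&=\sum_\gamma k(d(w,\gamma w'))+O(\tau^{-9})\\
&\ll\frac\tau L\Big(\tau^{-1/4}+\#\{\gamma:d(w,\gamma w')\leq\tau^{-1/2}\}\Big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Let $t\geq1$. By \eqref{eq:sph}, $\Phi_t\ll1$ and $\Phi_t'\ll t$ on $[0,1]$. The function $Y=\sqrt{\sinh r}\,\Phi_t$ solves $Y''+(t^2+q)Y=0$ with $q=(2\sinh r)^{-2}$. Since $q$ decreases, so does $(t^2+q)Y^2+Y'^2$, and this quantity is $O(t)$ at $r=1/t$. Hence $Y\ll t^{-1/2}$ and $Y'\ll t^{1/2}$ for $r\geq1/t$, which gives the bound for $\Phi_t$.

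In the same range write $Y=b_+e^{itr}+b_-e^{-itr}$, with $b_\pm=\frac12e^{\mp itr}(Y\pm Y'/(it))$. Then $b_\pm\ll t^{-1/2}$ and $|b_\pm'|=q|Y|/2t\ll t^{-1/2}/r$. In the integral for $k$ the range $t<\tau/2$ contributes $O(\tau^{-9})$. The remaining range gives \eqref{eq:k}, and also \eqref{eq:osc} with
\[
A_\pm(r)=\frac1{2\pi\sqrt{\sinh r}}\int_{\tau/2}^\infty h(t)e^{\pm i(t-\tau)r}\,b_\pm\, t\tanh(\pi t)\,dt.
\]

Finally apply \eqref{eq:pretrace}. The small eigenvalues contribute $O(e^{L/2}\tau^{-10})$. There are $O(e^L)=O(\tau^{1/4})$ terms with distance in $[1,L]$, each $O(\tau^{1/2}/L)$. There are $O(1)$ terms with distance in $[\tau^{-1/2},1]$, each $O(\tau^{3/4}/L)$. This proves \eqref{eq:G}.
\end{proof}

Taking $w=w'$ and $L=\frac14\log\tau$, and then using Cauchy--Schwarz, we obtain B\'erard's bound in the form
\begin{equation}\label{eq:berard}
|m_{z,w}|([t,t+\delta])\ll(t+2)\Big(\delta+\frac1{\log(t+2)}\Big),\qquad t\geq0,\quad0<\delta\leq1.
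\end{equation}

\begin{lemma}\label{lem:window}
Let $\nu$ be a probability measure on our compact set, and let $\eps\leq1$ satisfy $\tau^{-1/4}+\sup_x\nu(B(x,\tau^{-1/2}))\ll\eps$. If $b$ is a Borel function supported in $[\tau,\tau+1/L]$ with $|b|\leq1$, then
\[
\int\|b\,m_{z,w}\|_\VV^2\,d\nu(w)\ll(\tau/L)^2\,\eps\log^2(2/\eps).
\]
\end{lemma}

\begin{proof}
The map $f\mapsto\langle f,u_w\rangle$ from $L^2(\Omega)$ to $L^2(\nu)$, composed with its adjoint, is the operator with kernel $G$. By \eqref{eq:G} and Schur's test, this operator has norm $\ll\eps\tau/L$. Also $\|u_w\|^2\ll\tau/L$. Apply Lemma \ref{lem:RM} with $v=bh^{-1/2}v_z$, which satisfies $\|v\|^2\ll\tau/L$ because $h\geq1$ on the support of $b$.
\end{proof}

\subsection{Spectral expansion of the remainder}

Fix an even $\eta\in C_c^\infty(\RR)$ that equals $1$ near $0$ and vanishes at every $t_j>0$. Put
\[
a(t)=(1-\eta(t))\frac{\sqrt\pi\,\Gamma(it)}{\Gamma(3/2+it)}\ll(1+t)^{-3/2},\qquad\sigma=\sigma_{z,w}=a\,m_{z,w},
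\]
\[
\Sigma_U(s)=2\Re\int_{[0,U)}e^{its}d\sigma(t).
\]
Fix also an even smooth $\rho\geq0$, supported in $[-1,1]$, with $\int\rho=1$ and $\hat\rho\geq0$. Write $\rho_X(s)=X\rho(Xs)$.

\begin{prop}\label{prop:exp}
There is a bounded function $\mathcal R(y)$, tending to $0$ as $y\to\infty$, such that
\begin{equation}\label{eq:exp}
\|e(\cdot,z,w)-\rho_X*\Sigma_{X^2}\|_{L^6[y,y+1]}\leq\mathcal R(y)\qquad(y\geq3,\ X\geq e^{4y}),
\end{equation}
uniformly for $z,w$ in a compact set.
\end{prop}

\begin{proof}
Let a star denote division by $\sqrt{2\sinh s}$, and put $F=N^*-M^*$. We have $N,M,M'\ll e^s$, and $N$ is monotone. Hence $e(s,z,w)-F(s)\ll e^{-s}$, and the supremum and total variation of $F$ on $[y-1,y+2]$ are $O(e^{y/2})$. It follows that
\[
\int_y^{y+1}|F-\rho_X*F|^6\ll e^{3y}/X\leq e^{-y}.
\]
So it suffices to show that $\rho_X*F=\rho_X*\Sigma_{X^2}+O(1/X)+o(1)$, where $o(1)$ is bounded and tends to zero as $s\to\infty$, uniformly in $X$.

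The transform of the indicator function of $[0,s]$ is
\[
h_s(t)=2^{3/2}\int_{-s}^s(\cosh s-\cosh u)^{1/2}e^{itu}du.
\]
The function $\rho_X*N^*$ comes from a smooth compactly supported kernel. Thus \eqref{eq:pretrace} applies to it, with transform $\rho_X*h_s^*(t)$, the convolution being in $s$.

The terms $h_s(t_j)\phi_j(z)\phi_j(w)$ with $t_j\in[0,i/2]$ add up to the first three terms of $M$, with error $o(e^{s/2})$; see \cite[Lemmas 2.1, 2.2]{PR} or \cite[\S4]{Che}. Next, $h_s^*$ is the Fourier transform of a function that tends boundedly to $2$. Therefore $\frac1{4\pi}\int fh_s^*\,dr\to f(0)$ for $f\in C_c^\infty(\RR)$. It follows that
\[
\int\eta\,h_s^*\,dm_{z,w}\to\sum_{\mathfrak a}E_{\mathfrak a}(z,\tfrac12)\overline{E_{\mathfrak a}(w,\tfrac12)},
\]
which accounts for the last term of $M$.

For real $t\neq0$, \cite[Lemma 2.4]{Cha2} gives
\[
h_s^*(t)=2\Re\Big(\frac{\sqrt\pi\,\Gamma(it)}{\Gamma(3/2+it)}e^{its}\,{}_2F_1\big(-\tfrac12,\tfrac32;1-it;\tfrac1{1-e^{2s}}\big)\Big).
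\]
The hypergeometric series is $1+O(e^{-2s}/(1+|t|))$ for $s\geq1$. Hence
\[
(1-\eta(t))h_s^*(t)=2\Re(a(t)e^{its})+O(e^{-2s}(1+t)^{-5/2}).
\]
By \eqref{eq:berard} the error integrates to $O(e^{-2s})$. Convolution with $\rho_X$ multiplies $e^{its}$ by $\hat\rho(t/X)\ll(X/t)^2$, so the range $t\geq X^2$ contributes $O(1/X)$.
\end{proof}

Let $\Sigma$ be the limit of $\Sigma_U$ in the sense of distributions. Letting $X\to\infty$ in \eqref{eq:exp}, we see that $\Sigma$ is a function on $(3,\infty)$ and that
\begin{equation}\label{eq:exp2}
\|e(\cdot,z,w)-\Sigma\|_{L^6[y,y+1]}\leq\mathcal R(y).
\end{equation}

\subsection{Proof of Theorem \ref{thm:all}}

By \eqref{eq:pairs} and \eqref{eq:berard}, for $H\geq1$, $U\geq100$ and any $y$,
\begin{equation}\label{eq:trunc}
\frac1H\int_{y-H}^{y+H}|\Sigma_U|^2\ll\sum_{2\leq n\leq U+2}\frac1n\Big(\frac1H+\frac1{\log n}\Big)\ll\frac{\log U}H+\log\log U.
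\end{equation}
Take $X=e^{8T}$ in \eqref{eq:exp}. Minkowski's inequality removes the convolution, and we get
\[
\int_T^{T+H}|e(s,z,w)|^2ds\ll H+\int_{T-2H}^{T+2H}|\Sigma_{X^2}|^2\ll T+H\log T.
\]
The bound on $[0,T]$ follows by dyadic summation.\qed

\subsection{Proof of Theorem \ref{thm:main}}

Define $\tau_0=100$, $\tau_{n+1}=\tau_n+1/\log\tau_n$, and
\[
J_n=[\tau_n,\tau_{n+1}),\qquad W(\sigma)=\sum_{n\geq0}\|\sigma|_{J_n}\|_\VV^2.
\]

\begin{prop}\label{prop:crit}
If $W(\sigma_{z,w})<\infty$, then $e(\cdot,z,w)$ is $B^2$-almost periodic, and its mean square is $V(z,w)$.
\end{prop}

\begin{proof}
Fix $U=\tau_l$ and let $X=e^{4T}$. We have $\rho_X*\Sigma_U=\Sigma_U+O_U(1/X)$. So \eqref{eq:exp} gives, as $T\to\infty$,
\[
\|e-\Sigma_U\|_{2,T}^2\ll o(1)+\frac1T\int_{-2T}^{2T}|\Sigma_{X^2}-\Sigma_U|^2.
\]
Each $J_n$ that meets $[U,X^2)$ has length at least $1/(8T)$. By Lemma \ref{lem:gal},
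\[
\|e-\Sigma_U\|_{B^2}^2\ll\sum_{n\geq l}\|\sigma|_{J_n}\|_\VV^2,
\]
which tends to zero as $l\to\infty$. By the Riemann--Lebesgue lemma, $\Sigma_U$ differs by $o(1)$ from the trigonometric polynomial $2\Re\sum_{0<t<U}\sigma(\{t\})e^{its}$. The mean square of this polynomial is $2\sum_{0<t<U}|\sigma(\{t\})|^2$, a partial sum of \eqref{eq:V}.
\end{proof}

We use Frostman's lemma \cite[\S II]{Ca}: a planar Borel set of positive Hausdorff measure for a gauge $g$ carries a compactly supported probability measure $\nu$ with $\nu(B(x,r))\ll g(r)$ for all $x$ and all small $r$.

\emph{Part} (i). Let $\mathcal N_z=\{w:W(\sigma_{z,w})=\infty\}$. Suppose that it has positive measure for the gauge $(\log\log(1/r))^{-\kappa}$, with $\kappa>1$, and let $\nu$ be a Frostman measure on it. Apply Lemma \ref{lem:window} to each $J_n$, with $L=\frac14\log\tau_n$ and $\eps=(\log\log\tau_n)^{-\kappa}$. For $1<\kappa'<\kappa$ we get
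\[
\int W(\sigma_{z,w})\,d\nu(w)\ll\sum_n\frac{(\log\log\tau_n)^{-\kappa'}}{\tau_n\log^2\tau_n}\ll\int_{100}^\infty\frac{dt}{t\log t\,(\log\log t)^{\kappa'}}<\infty.
\]
This contradicts $\nu(\mathcal N_z)=1$. Proposition \ref{prop:crit} now gives (i).

\emph{Part} (ii). For these points and a basis of Hecke--Maass forms it is proved in \cite{CCLR} (see \S1.2 there) that
\[
\sum_{0<t_j\leq R}|\phi_j(z)\phi_j(w)|\ll R^2(\log R)^{-1/4}.
\]
Young \cite{Yo} proved that $E(z,\frac12+it)\ll(1+|t|)^{3/8+\eps}$ on compact sets. Together these give $|m_{z,w}|([0,R])\ll R^2(\log R)^{-1/4}$. Combining this with \eqref{eq:berard},
\[
W(\sigma)\leq\sum_n|\sigma|(J_n)^2\ll\sum_{R=2^k,\ k\geq1}\frac1{R^3}\cdot\frac R{\log R}\cdot\frac{R^2}{(\log R)^{1/4}}<\infty.
\]

\emph{Part} (iii). Suppose that the Borel set on which the bound fails has positive dimension. It then carries a measure $\nu$ with $\nu(B(x,r))\ll r^{2\alpha}$, for some $0<\alpha\leq1/4$. For large integers $y$ put $U=y^{4/\alpha}$, $X=e^{4y}$ and
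\[
I_y(w)=\int_{y-2}^{y+2}|\Sigma_{X^2}-\Sigma_U|^2.
\]
Apply Lemma \ref{lem:gal} to $e^{iyt}\sigma|_{[U,X^2)}$ with unit intervals, and then Lemma \ref{lem:window} with $L=1$ and $\eps=\tau^{-\alpha}$. This gives
\[
\int I_y\,d\nu\ll\sum_{n\geq U-1}n^{-1-\alpha}\log^2n\ll y^{-2}.
\]
So $\sum_yI_y(w)<\infty$ for $\nu$-almost every $w$. For such $w$, \eqref{eq:exp} and \eqref{eq:trunc} give $\int_y^{y+1}|e|^2\ll1+\log U+I_y(w)\ll\log y$, a contradiction.\qed

\section{Higher moments}

In this section we prove Theorem \ref{thm:moments}. Away from the elliptic fixed points, $\HH$ is covered by countably many closed discs $K$ with $\inf_{\gamma\neq1}d(K,\gamma K)>0$. Fix such a disc, choose $c_0$ below this infimum, and let $\nu$ be normalized area on $K$. We take $L=1$ throughout.

The next lemma is a form of Sogge's $L^6$ estimate \cite{So} that can be combined with Lemma \ref{lem:RM}.

\begin{lemma}\label{lem:cube}
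The operator on $L^2(\nu)$ with kernel $G(w,w')^3$ has norm $O(\tau\log\tau)$.
\end{lemma}

\begin{proof}
On $K\times K$ we have $G^3=k(d(w,w'))^3+O(\tau^{-7})$. A radial convolution operator on $L^2(\HH)$ has norm equal to the supremum of its transform on $\RR$. So it suffices to show that
\[
\int_0^1k(r)^3\Phi_\xi(r)\sinh r\,dr\ll\tau\log\tau\qquad(\xi\geq0).
\]
For $\xi\geq\tau/2$, Lemma \ref{lem:kernel} bounds the integral by $\tau^3\int_0^1(1+\tau r)^{-2}r\,dr\ll\tau\log\tau$.

Let $\xi<\tau/2$. The range $r<2/\tau$ contributes $O(\tau)$. On $[2/\tau,1]$, by \eqref{eq:osc},
\[
k(r)^3\sinh r=\sum_{j=\pm1,\pm3}e^{ij\tau r}C_j(r)+O(1),\qquad|C_j|+r|C_j'|\ll\tau^{3/2}r^{-1/2}.
\]
Insert \eqref{eq:sph} and put $\ell(r)=\log(\cosh r+\sinh r\cos\theta)$. Then $|\ell'|\leq1$ and $\ell''=1-\ell'^2$. So the phase $j\tau r+\xi\ell(r)$ has derivative at least $\tau/2$ in modulus, and second derivative $O(\tau)$. One integration by parts in $r$ gives $O(\tau)$, uniformly in $\theta$.
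\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
For integers $n\geq100$ let $\sigma_n=\sigma_{z,w}|_{[n,n+1)}$ and $F_n=\hat\sigma_n$. With $\tau=n$ we have $\sigma_n(I)=\langle\mathbf 1_{t\in I}v,u_w\rangle$, where $v=\mathbf 1_{[n,n+1)}ah^{-1/2}v_z$ and $\|v\|^2\ll n^{-2}$. The function $F_n^3$ is the Fourier transform of the measure
\[
\sigma_n^{*3}(I)=\langle\mathbf 1_{t_1+t_2+t_3\in I}\,v^{\otimes3},u_w^{\otimes3}\rangle_{L^2(\Omega^3)}.
\]
The vectors $u_w^{\otimes3}$ have inner products $G^3$. By Lemma \ref{lem:cube}, we may apply Lemma \ref{lem:RM} with $A\asymp n^3$ and $\eps=n^{-2}\log n$. Thus $Q_n(w)=\|\sigma_n^{*3}\|_\VV^{1/3}$ satisfies
\begin{equation}\label{eq:Q}
\int Q_n^6\,d\nu\ll n^{-5}\log^3n.
\end{equation}
By Lemma \ref{lem:gal} and the rapid decay of $\chi$, we have $T^{-1}\int|F_n|^6\chi(s/T)\,ds\ll Q_n^6$ for every $T>0$.

Let $R\geq128$ be a power of $2$ and $f_R=\sum_{R\leq n<2R}F_n$. Expand $f_R^3$ and group the terms according to $n_1+n_2+n_3$. Each group has at most $R^2$ terms. For $T\geq1$, two groups whose indices differ by more than $4$ are orthogonal for the weight $\chi(s/T)$. The inequalities of Cauchy--Schwarz and H\"older therefore give
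\[
\|f_R\|_{6,T}^6\ll R^2\sum_{n_1,n_2,n_3}\frac1T\int|F_{n_1}F_{n_2}F_{n_3}|^2\chi(s/T)\,ds\ll R^2\Big(\sum_{R\leq n<2R}Q_n^2\Big)^3.
\]
By \eqref{eq:Q} and Minkowski's inequality,
\[
\int\sup_{T\geq1}\|f_R\|_{6,T}^6\,d\nu\ll\log^3R.
\]
On the other hand, Lemmas \ref{lem:gal} and \ref{lem:window}, with $\eps=n^{-1/4}$, give
\[
\int\sup_{T\geq1}\|f_R\|_{2,T}^2\,d\nu\ll\sum_{R\leq n<2R}n^{-5/4}\log^2n\ll R^{-1/5}.
\]

Let $2\leq p<6$. By H\"older's inequality, the $L^p(\nu)$ norm of $\sup_{T\geq1}\|f_R\|_{p,T}$ is $O(R^{-\delta})$ for some $\delta=\delta(p)>0$. Hence $\sum_R\sup_{T\geq1}\|f_R\|_{p,T}<\infty$ for almost every $w\in K$. If $U\geq128$ is a power of $2$, then $\Sigma-\Sigma_U=2\Re\sum_{R\geq U}f_R$. So for these $w$, \eqref{eq:exp2} shows that $\|e-\Sigma_U\|_{B^p}\to0$ as $U\to\infty$. Since $\Sigma_U$ is a trigonometric polynomial plus $o(1)$, the function $e$ is $B^p$-almost periodic. Letting $p$ tend to $6$ along a sequence completes the proof.
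\end{proof}

\section{The diagonal and the integrated remainder}

In this section $\Gamma$ is cocompact and we prove Theorem \ref{thm:diag}. We need Zelditch's logarithmic rate of quantum ergodicity \cite{Ze} in a form that holds in short windows and is uniform in the $L^2$ norm of the observable.

\begin{lemma}\label{lem:QE}
For $\tau\geq100$ and $f\in L^2(\Gamma\backslash\HH)$ of mean zero,
\[
\sum_{\tau\leq t_j\leq\tau+1/\log\tau}\Big|\int f\phi_j^2\Big|^2\ll\frac\tau{\log^2\tau}\|f\|_2^2.
\]
\end{lemma}

\begin{proof}
We may assume that $f$ is real and $\tau$ is large. Passing to a subgroup of finite index, we may also assume that $\Gamma$ is torsion free. Choose $c_0$ less than the injectivity radius. For any $1\leq L\leq\frac14\log\tau$, the sum in the lemma is at most
\[
\sum_{t_j,t_l>0}h(t_j)h(t_l)\Big|\int f\phi_j\phi_l\Big|^2=\iint G(w,w')^2f(w)f(w')\,dw\,dw'.
\]
Insert \eqref{eq:G} and expand the square as a sum over $\gamma,\gamma'$. The error is $O(\|f\|_2^2)$.

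The terms $\gamma=\gamma'$ form the invariant operator with kernel $k^2$. By \eqref{eq:k}, its eigenvalue on a non-constant $\phi_j$ is
\begin{equation}\label{eq:eig}
2\pi\int_0^\infty k^2\,\Phi_{t_j}\sinh r\,dr\ll\frac\tau{L^2}\int_0^\infty|\Phi_{t_j}(r)|\,dr\ll\frac\tau{L^2}(1+|t_j|)^{-1/2}.
\end{equation}
Here we used Lemma \ref{lem:kernel} for $t_j\geq1$, and the exponential decay of $\Phi_{t_j}$ for the finitely many other non-constant eigenfunctions.

Split $f$ into its spectral components with $|t_j|>\log^4\tau$ and with $|t_j|\leq\log^4\tau$. It suffices to treat each separately. For the first take $L=1$. There are then no terms with $\gamma\neq\gamma'$, and \eqref{eq:eig} gives the result.

For the second take $L=c\log\tau$, with $c>0$ small. Again \eqref{eq:eig} is sufficient for the terms $\gamma=\gamma'$. Sobolev's inequality gives $\|f\|_{C^1}\ll(\log\tau)^{12}\|f\|_2$, so it remains to show that the other terms are $O(\tau^{1-c}\|f\|_{C^1}^2)$. After unfolding they become
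\begin{equation}\label{eq:cross}
\int_{\Gamma\backslash\HH}f(w')\sum_{\gamma\neq1}\int_\HH k(d(w,w'))\,k(d(w,\gamma w'))f(w)\,dw\,dw'.
\end{equation}
Only $O(e^{2L})$ elements $\gamma$ contribute, and for these $D=d(w',\gamma w')$ satisfies $1\ll D\leq2L$. Use polar coordinates $(r,\theta)$ for $w$, centred at $w'$, with $r\leq L$ and with $\gamma w'$ in the direction $\theta=0$. Then $r'=d(w,\gamma w')$ is given by
\[
\cosh r'=\cosh r\cosh D-\sinh r\sinh D\cos\theta.
\]

Put $\delta=e^{-10L}$. The region where $r\leq\delta$ or $|\sin\theta|\leq\delta$ has area $O(e^{-9L})$. By \eqref{eq:k}, $\|k\|_{L^3(\HH)}^2\ll\tau$. So by H\"older's inequality this region contributes $O(\tau e^{-3L}\|f\|_\infty)$ to the inner integral.

On the remaining region, the law of sines gives $\sinh r'\geq\sinh D\,|\sin\theta|\gg\delta$. Differentiating the formula for $\cosh r'$, we find
\[
\delta^2e^{-3L}\ll|\partial_\theta r'|\ll e^L,\qquad\partial_\theta^2r'\ll e^{3L}/\delta.
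\]
Insert \eqref{eq:osc} for $k(r')$ and integrate by parts once in $\theta$. The $\theta$-integral is then $O(\tau^{-1/2}e^{CL}\|f\|_{C^1})$, with $C$ an absolute constant. Also $\int|k(r)|\sinh r\,dr\ll\tau^{1/2}e^L$. Altogether \eqref{eq:cross} is
\[
\ll\big(\tau e^{-L}+e^{(C+3)L}\big)\|f\|_{C^1}^2\ll\tau^{1-c}\|f\|_{C^1}^2,
\]
provided that $c$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diag}]
Averaging over $z$, we see that \eqref{eq:exp} and \eqref{eq:exp2} hold for $\bar e$, with the measure $\bar\sigma=\vol^{-1}\sum_{t_j>0}a(t_j)\delta_{t_j}$. They therefore hold for $e(\cdot,z,z)-\bar e$, with the measure
\[
\sigma_z^0=\sum_{t_j>0}a(t_j)\psi_j(z)\delta_{t_j},\qquad\psi_j=\phi_j^2-\vol^{-1}.
\]
By the proof of Proposition \ref{prop:crit}, the first assertion will follow from $\int W(\sigma_z^0)\,dz<\infty$.

Fix $n$ and write $\tau=\tau_n$. The dual form of Lemma \ref{lem:QE} is
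\begin{equation}\label{eq:dual}
\Big\|\sum_{t_j\in J_n}c_j\psi_j\Big\|_2^2\ll\frac\tau{\log^2\tau}\sum_{t_j\in J_n}|c_j|^2.
\end{equation}
Integrating \eqref{eq:berard} shows that there are $O(\tau/\log\tau)$ indices with $t_j\in J_n$. Order them by the size of $t_j$, and split them into at most $P=\lceil\log^{1/2}\tau\rceil$ consecutive groups $\mathcal G$, each of size $O(\tau/(P\log\tau))$. An interval selects some complete groups and parts of at most two more. Therefore
\[
\|\sigma_z^0|_{J_n}\|_\VV^2\ll P\sum_{\mathcal G}\Big|\sum_{j\in\mathcal G}a(t_j)\psi_j(z)\Big|^2+\tau^{-3}\sum_{\mathcal G}\Big(\sum_{j\in\mathcal G}|\psi_j(z)|\Big)^2.
\]
Using $|\psi_j|\leq\psi_j+2\,\vol^{-1}$ and \eqref{eq:dual}, we obtain
\[
\int\|\sigma_z^0|_{J_n}\|_\VV^2\,dz\ll\frac P{\tau\log^3\tau}+\frac1{P\tau\log^2\tau}\ll\frac1{\tau\log^{5/2}\tau}.
\]
The sum over $n$ is $\ll\int_{100}^\infty t^{-1}(\log t)^{-3/2}dt<\infty$, as required.

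For the second assertion it now suffices to show that $\|\bar e\|_{B^2}<\infty$ if and only if $\mathcal P$ is bounded. By \eqref{eq:exp} with $X=e^{4T}$, and by \eqref{eq:pairs},
\[
\|\bar e\|_{2,T}^2\ll1+\sum_{\substack{0<t_j,t_l<e^{8T}\\|t_j-t_l|\leq1/T}}(t_jt_l)^{-3/2}\ll1+\mathcal P(T).
\]
In the last step the pairs with $\max(t_j,t_l)>e^T$ contribute $O(1)$, by \eqref{eq:berard}.

Conversely, suppose that $\|\bar e\|_{B^2}<\infty$. Let $\bar\Sigma$ be the distribution attached to $\bar\sigma$. Put $X=e^T$, $\zeta=e^{-3\pi i/4}$ and
\[
Z(s)=\sum_{t_j>0}t_j^{-3/2}\hat\rho(t_j/X)e^{it_js}.
\]
Stirling's formula gives $a(t_j)=\sqrt\pi\,\zeta\,t_j^{-3/2}+O(t_j^{-5/2})$. Thus $\rho_X*\bar\Sigma$ is a fixed non-zero multiple of $\Re(\zeta Z)$, up to $O(1)$. By \eqref{eq:exp2}, $\int_4^{T+1}(\Re\,\zeta Z)^2\ll T$.

Choose a smooth $0\leq\omega\leq1$, equal to $1$ on $[5,T]$ and supported in $[4,T+1]$, with derivatives bounded independently of $T$. Then $\hat\omega(x)\ll|x|^{-3}$, so $\int\omega Z^2\ll1$. From $|Z|^2=2(\Re\,\zeta Z)^2-\Re(\zeta^2Z^2)$ we deduce that $\int_5^T|Z|^2\ll T$. Moreover $\int_{-5}^5|Z|^2\ll\log X=T$ by \eqref{eq:pairs}, and $Z(-s)=\overline{Z(s)}$.

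Finally, the coefficients of $Z$ are non-negative, and $\hat\rho\geq\cos1$ on $[0,1]$. The positivity of the Fej\'er kernel then gives
\[
\mathcal P(T)\ll\frac1T\int_{-T}^T\Big(1-\frac{|s|}T\Big)|Z(s)|^2ds\ll1.\qedhere
\]
\end{proof}

\end{document}
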